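\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\A}{\mathcal A_L}
\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}\newcommand{\cP}{\mathcal P}
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title{Ising droplets resolve their singularities at once}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Start the zero-temperature Ising dynamics on $\Z^2$ from any
configuration whose ``$-$'' region has diameter and perimeter $O(L)$. We
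prove that in the diffusive scaling, after a vanishing random time, the
droplet is trapped forever between two classical solutions of the
anisotropic curve-shortening flow whose areas differ by at most
$L^{-1/100}$. Lacoin, Simenhaus and Toninelli proved convergence to this
flow for smooth initial droplets. Our result needs no smoothness and no
topological assumption, and it covers initial conditions from which the
flow is not unique. In particular a figure-eight droplet follows one of
two deterministic evolutions, as those authors conjectured, and the
choice can be genuinely random.

The proof combines an entropy bound, a Hardy inequality for the contours,
and a logarithmic estimate on the distance between neighboring pieces of
the interface.
\end{abstract}
\maketitle

\section{Introduction}

Under the zero-temperature Glauber dynamics of the planar Ising model, a
droplet of linear size $L$ disappears in a time of order $L^2$. Spohn
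\cite{Sp} predicted that on this scale its boundary moves by an explicit
anisotropic curve-shortening flow. Chayes, Schonmann and Swindle
\cite{CSS} computed the rate of loss of area for a modified dynamics, and
Cerf and Louhichi \cite{CL} studied the initial drift. The prediction was
proved by Lacoin, Simenhaus and Toninelli, first for smooth convex
droplets \cite{LST1} and then for droplets bounded by a smooth Jordan
curve with finitely many inflection points \cite[Theorem 2.2]{LST2}. To
our knowledge, the latter is still the most general convergence theorem
for this dynamics. At positive temperature much less is known; see
\cite{GG} for a recent polynomial bound on the mixing time.

By monotonicity, the theorem of \cite{LST2} extends to any droplet whose
inner and outer smooth approximations have the same limiting evolution.
This fails as soon as the boundary crosses or touches itself. For a figure
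eight, the inner approximations have two components and lose area at rate
$4$, while the outer ones lose it at rate $2$. Comparison arguments leave
room for many evolutions in between, in which the crossing survives for a
while. It was conjectured in \cite[Section 2.1]{LST2} that the Ising model
selects only the two extreme ones, at random. Selection results of this
type are known for curvature flow perturbed by a spatially constant noise
\cite{DLN,SY}, where comparison is again available.

We show that, for every initial condition of bounded rescaled perimeter,
the dynamics removes all the singularities of the interface in a vanishing
time and then follows a classical solution (Theorem \ref{th:main}). The
figure-eight dichotomy follows (Theorem \ref{th:eight}).

From \cite{LST1,LST2} we use only the existence theorem for the
deterministic flow. The probabilistic part starts from the entropy method
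of \cite{GPV}, which Dagallier \cite{Da} applied to a reversible
modification of the model, and from the link with the exclusion process
\cite{Sp}. For the true dynamics the entropy bound loses a factor
$\log L$, and it does not prevent two pieces of the interface from merging
tangentially. The main step, Proposition \ref{pr:gap}, rules this out. It
is a microscopic counterpart of Moser's estimate \cite{Mo} on the
logarithm of a positive caloric function, applied to the distance between
neighboring pieces. The barrier of Section \ref{sec:avoid} is modelled on
Ilmanen's proof \cite{Il} of the avoidance principle for Brakke flows.

\section{Model and results}

Spins $\pm1$ sit on the \emph{cells} (closed unit squares) of $\Z^2$. At
rate one each spin adopts the sign of the majority of its four neighbors,
ties being broken by a fair coin. Let $\Gamma=\Gamma(\sigma)$ be the union
of the edges that separate opposite spins, and $H(\sigma)$ their number.
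Let $\A(t)$ be the union of the ``$-$'' cells \emph{at time $L^2t$},
scaled by $1/L$, and put $\Gamma_t=\partial\A(t)$. Our only assumption is
that, for some fixed $K$,
\begin{equation}\label{hyp}
\A(0)\subset[-1,1]^2,\qquad H(\sigma(0))\le KL .
\end{equation}
The dynamics preserves both properties. We write $|\cC|$ for the area of a
set, $\cC^{(\eta)}$ for its $\eta$-neighborhood, and $\cC^{(-\eta)}$ for
the set of points at distance at least $\eta$ from its complement.
``W.h.p.'' means with probability tending to one as $L\to\infty$.

The limit equation prescribes the normal velocity in terms of the
curvature $k$ and the tangent angle $\theta$:
\begin{equation}\label{flow}
\partial_t\gamma=a(\theta)k\,\mathbf N,\qquad
a(\theta)=\tfrac12\,(|\cos\theta|+|\sin\theta|)^{-2}.
\end{equation}
Call a curve \emph{admissible} if it is a $C^\infty$ Jordan curve in
$[-2,2]^2$ with finitely many inflection points; for instance it may be
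analytic. By \cite[Theorem 2.1]{LST2}, an admissible $\gamma$ enclosing an
area $2T_\gamma$ starts a solution $(\gamma_t)_{t<T_\gamma}$ of
\eqref{flow}. It consists of Jordan curves whose curvature is continuous
in space and time, encloses the area $2(T_\gamma-t)$, and shrinks to a
point. Disjoint solutions stay disjoint, by the maximum principle. An
\emph{admissible domain} $\cD$ is a possibly empty compact domain bounded
by finitely many disjoint admissible curves, and $\cD_t$ is the domain
bounded by those that survive at time $t$.

\begin{theorem}\label{th:main}
Fix $K,\eta>0$. Uniformly over initial conditions satisfying \eqref{hyp},
w.h.p.\ there are a time $\tau\le(\log L)^{-1/4}$ and admissible domains
$\cD^-\subset\cD^+$, of perimeter at most $3K$, such that:
\begin{enumerate}
\item for $t\le\tau$ we have $|\A(t)\triangle\A(0)|\le\eta$, and the sets
$\Gamma_t$ and $\partial\cD^\pm$ lie in $\Gamma_0^{(\eta)}$;
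\item for all $t\ge0$,
\[
\cD^-_t\subset\A(\tau+t)\subset\cD^+_t
\qquad\text{and}\qquad|\cD^+_t\setminus\cD^-_t|\le L^{-1/100}.
\]
\end{enumerate}
Here $\tau$ is a stopping time and $\cD^\pm$ are functions of $\A(\tau)$.
\end{theorem}

Thus all the macroscopic randomness is produced at time $0^+$. To describe
it in the case raised in \cite{LST2}, say that $\A(0)$ \emph{approximates}
a compact set $\cC$ if, for each $\varepsilon>0$,
$\cC^{(-\varepsilon)}\subset\A(0)\subset\cC^{(\varepsilon)}$ for large
$L$. If $\cC$ and its complement are connected, put
$\cC_t=\bigcap\cP_t$, where $\cP$ runs over the admissible Jordan domains
that contain $\cC$ in their interior. Then $|\cC_t|=(|\cC|-2t)_+$.

\begin{theorem}\label{th:eight}
Let $\cG,\cH\subset[-1,1]^2$ be closed Jordan domains with rectifiable
boundaries and exactly one common point, and let $\cF=\cG\cup\cH$. Suppose
that $\A(0)$ approximates $\cF$ and satisfies \eqref{hyp}. Then for every
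$\eta>0$, w.h.p.,
\[
\text{either}\quad\sup_{t\ge0}|\A(t)\triangle\cF_t|\le\eta
\quad\text{or}\quad
\sup_{t\ge0}|\A(t)\triangle(\cG_t\cup\cH_t)|\le\eta .
\]
If $\A(0)=[-1,0]^2\cup[0,1]^2$ and $\eta$ is small, the probability of
each alternative tends to $1/2$.
\end{theorem}

The two lobes may meet transversally or tangentially. The natural
discretization of $\cF$, which keeps the cells whose rescaled center is in
$\cF$, satisfies the assumptions.

\subsection{Generalizations and open problems}
If $\cP\subset\cP'$ are admissible Jordan domains, the area formula gives
\begin{equation}\label{nest}
\cP_t\subset\cP'_t,\qquad|\cP'_t\setminus\cP_t|\le|\cP'\setminus\cP|.
\end{equation}
\begin{enumerate}[i.]
\item \emph{A rate for smooth droplets.} Let $\A(0)$ be the natural
discretization of an admissible Jordan domain $\cD\subset[-1,1]^2$, as in
\cite{LST2}. Apply Proposition \ref{pr:avoid} below to the two curves
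parallel to $\partial\cD$ at distance $5L^{-1/40}$. By \eqref{nest},
w.h.p.\ $\sup_t|\A(t)\triangle\cD_t|=O(L^{-1/40})$, and the extinction
time is $|\cD|/2+O(L^{-1/40})$.
\item \emph{Rough Jordan curves.} If $\cD\subset(-1,1)^2$ is any closed
Jordan domain with $|\partial\cD|=0$, then
$\sup_t|\A(t)\triangle\cD_t|\to0$ in probability for every approximating
sequence, whatever its perimeter. This follows from i., \eqref{nest} and
monotonicity, and could equally be deduced from \cite{LST2}. Compare
\cite{La} for the isotropic flow.
\item \emph{What is left open.} Our exponents are not optimized, and we do
not identify the fluctuations. We do not prove that generalized solutions
such as $\cF_t$ are smooth for $t>0$; accordingly, Theorem \ref{th:eight}
is stated in area rather than in Hausdorff distance.
\end{enumerate}

\section{Proof of Theorems \ref{th:main} and \ref{th:eight}}

From now on \eqref{hyp} is in force and $L$ is large. The constants $C,c$
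and all error terms are uniform given $K$. The first ingredient says that
the interface avoids classical solutions. It is uniform in the curve,
however large its curvature.

\begin{proposition}\label{pr:avoid}
Let $r=L^{-1/40}$ and let $\gamma$ be admissible, with
$\dist(\gamma,\Gamma_0)\ge4r$. With probability at least $1-L^{-1/50}$, we
have $\dist(\gamma_t,\Gamma_t)\ge2r$ for all $t<T_\gamma$.
\end{proposition}

The second says that the interface soon has no branch points.

\begin{proposition}\label{pr:annuli}
There is a stopping time $\tau$ such that, w.h.p.,
$\tau\le(\log L)^{-1/4}$ and $\A(\tau)$ determines a union $\cN$ of at
most $\log L$ disjoint closed annuli, bounded by admissible curves of
total length at most $3K$, with
\[
\Gamma_\tau\subset\cN\subset\Gamma_\tau^{(L^{-1/100})},\qquad
|\cN|\le L^{-1/100},\qquad
\dist(\Gamma_\tau,\partial\cN)\ge4L^{-1/40}.
\]
\end{proposition}

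\begin{lemma}\label{le:short}
For every $\eta>0$, w.h.p., $\Gamma_t\subset\Gamma_0^{(\eta)}$ and
$|\A(t)\triangle\A(0)|\le\eta$ for all $t\le(\log L)^{-1/4}$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{th:main} given these three statements]
Let $\cD^+=\A(\tau)\cup\cN$ and let $\cD^-$ be the closure of
$\A(\tau)\setminus\cN$. Claim (1) follows from Lemma \ref{le:short}.
Restart the dynamics at time $\tau$ and apply Proposition \ref{pr:avoid}
to each component of $\partial\cN$. W.h.p.\ the interface stays at distance
$2L^{-1/40}$ from each of these curves until the curve disappears. Only
cells adjacent to the interface can flip, so the interface crosses none of
the curves. Hence every region outside the evolving annuli keeps its
sign, which gives the inclusions in (2). The area bound follows from
\eqref{nest}, applied to each annulus.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:eight}]
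Fix $\delta>0$. Choose admissible Jordan domains $\cG',\cH'$ in the
interiors of $\cG,\cH$, and $\cF'$ containing $\cF$ in its interior, such
that $\mathcal R=\cF'\setminus(\cG'\cup\cH')$ has area at most $\delta$.
At all times $\cF'_t,\cG'_t,\cH'_t$ differ from $\cF_t,\cG_t,\cH_t$ by an
area at most $\delta$. By Theorem \ref{th:main}, w.h.p.\
$\partial\cD^-\subset\mathcal R$ and $\cG'\cup\cH'\subset\cD^-$.

Sort the components of $\partial\cD^-$ according to whether they enclose
both $\cG'$ and $\cH'$, only $\cG'$, only $\cH'$, or neither. Let
$n_F,n_G,n_H$ be the sizes of the first three families. Each of these
families is nested, and \eqref{nest} compares its members with $\cF'$,
$\cG'$ and $\cH'$ respectively. The curves of the last family together
enclose an area at most $\delta$ at all times. So, outside a set of area
$4\delta$,
\[
\mathbf 1_{\cD^-_t}\equiv n_F\mathbf 1_{\cF'_t}+n_G\mathbf 1_{\cG'_t}
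+n_H\mathbf 1_{\cH'_t}\pmod 2 .
\]
Both $n_F+n_G$ and $n_F+n_H$ are odd. Modulo $2$, the right side is
therefore $\mathbf 1_{\cF'_t}$ if $n_F$ is odd, and
$\mathbf 1_{\cG'_t\cup\cH'_t}$ otherwise. The time shift $\tau$ is
harmless, since these three fixed flows are uniformly continuous in area.
As $\delta$ is arbitrary, the dichotomy follows.

For the last claim, consider first four infinite quadrants of alternating
signs. Every accessible configuration is obtained by flipping Young
diagrams at the origin, either in the two ``$-$'' quadrants or in the two
``$+$'' quadrants. These two families share only the initial state. Within
a family, the diagrams evolve as two independent symmetric exclusion
processes started from a step. The side of the largest square in a diagram
is the number of particles to the right of the origin, and at time $u$ its
mean is of order $\sqrt u$. By negative correlations
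\cite[Proposition VIII.1.7]{Li}, its variance is at most its mean and it
vanishes with probability at most $e^{-c\sqrt u}$. So the initial state is
transient. By symmetry the chain settles in either family with probability
$1/2$, and for large $u$ both diagrams then contain a square of side
$c\sqrt u$ with probability close to one.

Take $u=L^{2-1/50}$. W.h.p., up to time $u$, the diagrams growing at the
corners of the two finite squares have diameter $o(L)$, because exclusion
particles can be carried by simple random walks. So they do not interact,
and the above description applies near the origin. With probability
$1/2+o(1)$ each, the squares are then separated, or joined, by a channel
of rescaled width at least $cL^{-1/100}\gg L^{-1/40}$. In the first case,
apply Proposition \ref{pr:avoid} to two curves closely surrounding the two
pieces. In the second, apply it to one curve inside the droplet that
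encloses almost all of it. At a small fixed time $t$, the area lost is at
least $4t-o(1)$ in the first case and at most $2t+o(1)$ in the second.
This identifies the alternative.
\end{proof}

\section{A priori estimates}

This section is in lattice units. A cell with at least three sides in
$\Gamma$ is \emph{unstable}: it flips at rate $1$, and its flip lowers
$H$. A cell with exactly two sides in $\Gamma$ is a \emph{tie}: it flips
at rate $1/2$, and its flip preserves $H$. A tie is a \emph{corner} if the
two sides are adjacent and a \emph{neck} if they are opposite. No other
cell flips. We write $\sigma^z$ for $\sigma$ flipped at $z$; this changes
the status of the four sides of $z$. Put
\begin{gather*}
g(\sigma)=\int_0^{8L^2}\mathbb P(\sigma(t)=\sigma)\,dt,\qquad
g[Y]=\sum_\sigma g(\sigma)Y(\sigma),\\
\cE(f)=\sum_\sigma\sum_{z\text{ tie}}
\Big(\sqrt{f(\sigma^z)}-\sqrt{f(\sigma)}\Big)^2 .
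\end{gather*}

\subsection{Entropy and defects}

\begin{lemma}\label{le:ent}
We have $g[\#\{\text{unstable cells}\}]\le KL$ and $\cE(g)\le CL\log L$.
\end{lemma}

\begin{proof}
The first quantity is the expected number of flips that lower $H$. For the
second, let $f_t$ be the law of $\sigma(t)$, let
$\pi(\sigma)=L^{-3H(\sigma)}$ and $u=f_t/\pi$. Since $\Gamma$ determines
$\sigma$, we have $\sum\pi\le(1+L^{-3})^{CL^2}\le C$. Thus
$\sum f_t\log u$ is at least $-C$, and at time $0$ it is at most
$3KL\log L$. The contribution of ties to its time derivative is at most
$-\cE(f_t)$, because $(x-y)\log(x/y)\ge4(\sqrt x-\sqrt y)^2$. An unstable
cell $z$ contributes
\[
f_t(\sigma)\log\frac{u(\sigma^z)}{u(\sigma)}
\le\pi(\sigma)u(\sigma^z)\le L^{-6}f_t(\sigma^z),
\]
and these terms add up to at most $CL^{-4}$. Integrate in time, and use
that $\cE$ is convex and homogeneous of degree one.
\end{proof}

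A \emph{defect} is an unstable cell, a neck, or a vertex of degree four in
$\Gamma$. A configuration without defects is \emph{regular}, and $g_*$ is
$g$ multiplied by the indicator of regularity. A \emph{U-turn} of length
$k$ is a straight segment of $k$ edges of $\Gamma$, its \emph{base},
together with two perpendicular edges of $\Gamma$ attached at its ends on
the same side. Throughout, $B=L(\log L)^{14}$.

\begin{lemma}\label{le:def}
The three quantities $g[\#\{\text{defects}\}]$,
$g_*[\#\{z\text{ tie}:\sigma^z\text{ is not regular}\}]$ and $\cE(g_*)$
are at most $CB$.
\end{lemma}

\begin{proof}
Along any sequence $\sigma_0,\dots,\sigma_k$ of flips of ties,
\begin{equation}\label{path}
g(\sigma_0)\le2g(\sigma_k)+2k\sum_{i=1}^k
\Big(\sqrt{g(\sigma_i)}-\sqrt{g(\sigma_{i-1})}\Big)^2 .
\end{equation}
At most five flips can make a given irregular configuration regular. So by
\eqref{path} with $k=1$, the first bound implies the other two.

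Let $R=\lceil\log^2L\rceil$. Consider a rectangle $Q$, with sides at most
$R$, that has two adjacent sides contained in $\Gamma$. Flip its cells row
by row, starting where these two sides meet. When its turn comes, each
cell has two adjacent sides in $\Gamma$, so it is either a corner or
unstable. If we meet an unstable cell, we stop and call $Q$
\emph{blocked}. Otherwise no other edge of $Q$ is in $\Gamma(\sigma)$, and
we call $Q$ \emph{free}. A U-turn of length at most $R$ gives a blocked
rectangle of width one.

A given flip, or a given final unstable cell, arises from at most $CR^4$
pairs $(\sigma,Q)$. By \eqref{path} and Lemma \ref{le:ent},
$g[\#\{\text{blocked rectangles}\}]\le CR^6L\log L$. A free $R\times R$
square is monochromatic, and each of its $\binom{2R}R\ge2^R$ Young
diagrams can be flipped through corners. The result, together with $Q$ and
its original sign, determines $\sigma$. Averaging \eqref{path} over the
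diagrams gives
\[
g[\#\{\text{free }R\times R\text{ squares}\}]
\le C2^{-R}L^4+CR^4L\log L .
\]

It remains to find one of these objects at every vertex of degree four and
at every neck. Degrees are even, so a maximal straight segment of $\Gamma$
ends with a perpendicular edge. From a vertex of degree four, follow the
segments going north and east. Either both have length at least $R$, and
they span a blocked or free square, or one of them is the base of a U-turn
of length less than $R$.

Now let $z$ be a neck whose vertices have degree two, say with its top and
bottom in $\Gamma$. One more edge of $\Gamma$ leaves each vertex of $z$.
Unless $\sigma$ or $\sigma^z$ has a U-turn of length one there, these four
edges are alternately vertical and horizontal. By symmetry, assume that
the one at the top left vertex is vertical, and follow the segments going
north and east from this vertex. If both have length at least $R$, they
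span a square. If the north one is shorter, its end gives a U-turn of
length at most $R$, in $\sigma$ if it turns east and in $\sigma^z$ if it
turns west. If the east one is shorter, its end gives such a U-turn in
$\sigma$ if it turns north and in $\sigma^z$ if it turns south. The
passage from $\sigma$ to $\sigma^z$ is handled by \eqref{path}.
\end{proof}

\subsection{A Hardy inequality}
In a regular configuration $\Gamma$ is a disjoint union of simple closed
\emph{contours}, which we orient with ``$-$'' on the left. A contour has
vertices $X_j$ and steps $\xi_j=X_j-X_{j-1}$, indexed periodically. We view
$(\xi_j)$ as a word in four letters. \emph{Flipping a corner exchanges two
consecutive perpendicular letters}, and each such exchange is the flip of
a corner. For the edge $e$ carrying $\xi_j$, let
\[
\delta(e)=\min\{|i-j|:\xi_i=-\xi_j\},\qquad\text{and put}\qquad
W_b=\sum_{e}(\delta(e)+b)^{-2}.
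\]

\begin{lemma}\label{le:hardy}
For $b\ge1$ we have $g_*[W_b]\le CL\log L+CB/b$.
\end{lemma}

\begin{proof}
Consider regular configurations with one tagged letter. Move the tagged
letter forward by exchanging it with the next one, provided the result is
regular. If the two letters are equal, only the tag moves. Each move
decreases by one the distance to the first opposite letter ahead. So the
tagged configurations split into finite chains
$(\sigma_i,e_i)_{0\le i\le m}$, along which $\delta(e_i)\ge\min(i,m-i)$.
With $u_i=\sqrt{g(\sigma_i)}$, the discrete Hardy inequality gives
\[
\sum_{i=0}^m\frac{u_i^2}{(i+b)^2}
\le8\sum_{i=1}^m(u_i-u_{i-1})^2+\frac{4u_0^2}b ,
\]
and likewise from the other end. Now sum over the chains. A flip moves only
two letters, so the gradient terms give at most $C\cE(g)$. A chain ends
only at a flip that destroys regularity, so by Lemma \ref{le:def} the end
terms give at most $CB/b$.
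\end{proof}

Let $U_k$ be the number of U-turns of length at most $k$. Taking $b=1$, we
get
\begin{equation}\label{small}
g_*[U_k]\le Ck^2B,\qquad
g_*[\mathbf 1\{\text{some contour has length}\le k\}]\le CkB .
\end{equation}

\subsection{Local equilibrium}
Let $\nu$ be the uniform law on the rearrangements $\omega$ of a given
word of length at most $\ell$. For $h\ge0$ let
$\cE_\circ(h)=\sum_{\omega,j}(\sqrt{h(\omega^j)}-\sqrt{h(\omega)})^2$,
where $\omega^j$ has the letters $j$ and $j+1$ exchanged. For words in two
letters, the logarithmic Sobolev inequality for the exclusion process
\cite{Y,LY} says that the entropy of $h/\sum h$ relative to $\nu$ is at
most $C\ell^2\cE_\circ(h)/\sum h$, with $C$ universal. Pinsker's
inequality and the entropy inequality then give
\begin{align}
\Big|\sum h\,(Y-\nu[Y])\Big|
&\le C\ell\,\|Y\|_\infty\Big(\cE_\circ(h)\sum h\Big)^{1/2},\label{pinsker}\\
\sum_{\omega\in E}h(\omega)
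&\le\frac{C\ell^2}{\kappa}\,\cE_\circ(h)+e^{-\kappa}\sum h
\qquad\text{if }\nu(E)\le e^{-2\kappa},\ \kappa\ge1.\label{rare}
\end{align}
By tensorization, these bounds also hold for pairs of two-letter words.
With four letters, \eqref{rare} holds if $E$ depends only on the positions
of one letter, since taking a marginal decreases $\cE_\circ$.

A \emph{window} is a regular configuration with a marked arc of $\ell$
steps, in a contour longer than $\ell$. Group the windows into classes by
fixing the starting point of the arc, its multiset of letters, and the
rest of $\Gamma$. In each class, put $h(\omega)=g(\sigma)$ if the
rearrangement $\omega$ comes from a window with configuration $\sigma$,
and $h(\omega)=0$ otherwise. A corner lies in at most $\ell$ windows, so
\begin{equation}\label{classes}
\sum_{\rm classes}\sum h\le CL^3,\qquad
\sum_{\rm classes}\cE_\circ(h)\le C\ell\,\cE(g_*)\le C\ell B .
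\end{equation}

Let $s=L/(\log L)^{25}$. Call $\sigma$ \emph{flat} if it is regular, its
contours are longer than $10s\log L$, its U-turns are longer than
$L^{1/3}$, and each vertex $X_j$ has a \emph{direction} $\zeta_j$, with
$|\zeta_j|_1=1$, such that
\begin{equation}\label{flat}
|X_{i'}-X_i-(i'-i)\zeta_j|\le C\frac{|i'-i|}{\log L}+C\log^7L
\qquad\text{for }i,i'\in[j-s,j+s].
\end{equation}

\begin{lemma}\label{le:flat}
We have $g[\mathbf 1\{\text{not flat}\}]\le L^2/\log L$.
\end{lemma}

\begin{proof}
The first three conditions are handled by Lemma \ref{le:def} and
\eqref{small}. Put $\bar\xi^{\,\ell}_j=(X_{j+\ell}-X_j)/\ell$ and
$\alpha=\log^{-2}L$. Let $\ell_0$ and $\ell_1$ be the first powers of two
above $\log^7L$ and $s\log L$, and let $\ell\in[\ell_0,\ell_1]$ be a power
of two.

Suppose that $|\bar\xi^{\,\ell}_j-\bar\xi^{\,\ell}_{j+\ell}|>\alpha$ for
some $j$. Then there are at least $c\alpha\ell$ windows of length $2\ell$
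in which the counts of some letter in the two halves differ by
$c\alpha\ell$. By Hoeffding's inequality, such a difference has
$\nu$-probability at most $e^{-c\alpha^2\ell}$. By \eqref{rare} and
\eqref{classes}, the configurations in question have $g_*$-mass at most
$C\alpha^{-3}\ell B$. The sum over $\ell$ is $O(L^2/\log^4L)$.

For the remaining configurations,
$|\bar\xi^{\,\ell}_j-\bar\xi^{\,2\ell}_j|\le\alpha$ at every scale, so
$|\bar\xi^{\,\ell_0}_j-\bar\xi^{\,\ell_1}_j|\le C/\log L$. Moreover
$\bar\xi^{\,\ell_1}_j$ changes by at most $C/\log L$ when $j$ moves by
$s$. This gives \eqref{flat} with $\zeta_j=\bar\xi^{\,\ell_0}_j$. Finally
$|\zeta_j|_1=1$, because an arc containing two opposite letters contains a
U-turn.
\end{proof}

\section{Proof of Proposition \ref{pr:avoid} and Lemma \ref{le:short}}
\label{sec:avoid}

In this section space and time are rescaled. Let
$\mu_t=\frac1{2L}\sum_v\deg(v)\,\delta_{v}$, where the sum runs over the
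vertices of $\Gamma_t$. This measure has mass at most $K$. For a smooth
function $\phi(x,t)$, let $\|\phi\|$ be the supremum of its space
derivatives of orders one to three, and put
\[
\mathcal Q\phi=\partial_t\phi
-\tfrac12\min_{|\zeta|_1=1}D^2\phi(\zeta,\zeta).
\]

\begin{lemma}\label{le:mass}
If $\phi\ge0$ is smooth on $\R^2\times[0,T]$ and $T\le8$, then
\[
\mathbb E\sup_{t\le T}\Big(\mu_t(\phi)-\mu_0(\phi)
-\int_0^t\mu_u(\mathcal Q\phi)\,du\Big)\le C\|\phi\|L^{-1/5}.
\]
\end{lemma}

\begin{proof}
Flipping a neck changes no degree, and flipping an unstable cell increases
none. So we need only consider corners. Their flips change $\mu_t(\phi)$
by $O(\|\phi\|L^{-2})$ and occur at total rate $O(L^3)$. Hence the
martingale part contributes $O(\|\phi\|L^{-1/2})$.

Write $\hat\phi(X)=\phi(X/L,t)$. In a regular configuration, the drift due
to flips is the sum over the contours of
\begin{multline}\label{drift}
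\frac L2\sum_j\Big[\hat\phi(X_j+\xi_{j+1}-\xi_j)-\hat\phi(X_j)\Big]\\
=\frac L2\sum_j\Big[\hat\phi(X_j+\xi_{j+1}-\xi_j)+\hat\phi(X_j)
-\hat\phi(X_{j+1})-\hat\phi(X_{j-1})\Big].
\end{multline}
By Taylor's formula, the total is
$-\frac1{2L}\sum D^2\phi(X_j/L)(\xi_j,\xi_{j+1})+O(\|\phi\|/L)$. In an
irregular configuration, split $\Gamma$ into closed trails. Then the left
side of \eqref{drift} gives the drift up to a bounded number of terms per
defect, so the drift is $O(\|\phi\|\,\#\{\text{defects}\})$. By Lemma
\ref{le:def}, irregular times contribute $O(\|\phi\|B/L^2)$.

For regular $\sigma$, take $\ell=\lfloor\sqrt L\rfloor$. Let $d_j$ be the
distance from the matrix
$\ell^{-1}\sum_{i=j+1}^{j+\ell}\xi_i\otimes\xi_{i+1}$ to the set
$\{\zeta\otimes\zeta:|\zeta|_1=1\}$. The drift exceeds
$\mu_t(\mathcal Q\phi-\partial_t\phi)$ by at most
$C\|\phi\|(\ell+\sum_jd_j)/L$. At most $C\ell U_\ell$ of the arcs involved
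contain opposite letters. The others are words in two perpendicular
letters. Under $\nu$, the entries of their matrix have variance
$O(1/\ell)$, and its mean is $\zeta\otimes\zeta+O(1/\ell)$, where $\zeta$
is the mean step. Thus $\nu[d_j]\le C\ell^{-1/2}$. By \eqref{small},
\eqref{pinsker} and \eqref{classes},
\[
g_*\Big[\sum_jd_j\Big]
\le C\ell^3B+CL^3\ell^{-1/2}+C\ell(\ell BL^3)^{1/2}=L^{11/4+o(1)}.
\]
Dividing by $L^3$ gives the claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:avoid}]
\emph{Step 1: the barrier.} Let $d(x,t)=\dist(x,\gamma_t)$ and
$\phi=(3r-d)_+^2$. We claim that, when $|\zeta|_1=1$, the function
$(\lambda,t)\mapsto\phi(x+\lambda\zeta,t)$ is a viscosity subsolution of
$\partial_t=\frac12\partial_\lambda^2$ in the region where $d>2r$.

Let a smooth function $\chi$ touch it from above at $(0,t)$. If
$\phi(x,t)=0$, then $\chi$ has a local minimum there and
$\chi_t=0\le\frac12\chi_{\lambda\lambda}$. Otherwise $z=3r-d\in(0,r)$. Let
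$y\in\gamma_t$ be nearest to $x$ and put $\mathbf n=(x-y)/d$. Let
$\mathbf t$ be a unit tangent and $-k\mathbf n$ the curvature vector at
$y$. We have $d(x,t+u)\le d+aku+o(u)$ for both signs of $u$, so
$\chi_t=-2zak$.

Write $\zeta=\alpha\mathbf t+\beta\mathbf n$, choosing $\mathbf t$ so that
$\alpha\ge0$. Since $\sqrt{2a}=1/|\mathbf t|_1$, we have
$|\alpha-\sqrt{2a}|\le\sqrt2|\beta|$. Comparing $x+\lambda\zeta$ with the
point of $\gamma_t$ at arc length $\sqrt{2a}\,\lambda$ from $y$ gives
\[
d(x+\lambda\zeta,t)\le d+\beta\lambda+(ak+\beta^2/d)\lambda^2+o(\lambda^2).
\]
Hence $\frac12\chi_{\lambda\lambda}\ge-2zak+\beta^2(1-2z/d)\ge\chi_t$, as
claimed.

Put $\varepsilon=r^3$. For $t\le T_\gamma-\varepsilon$, let
$\tilde\phi(x,t)$ be a smooth average of $\phi(x+y,t+u)$ over $|y|<r/100$
and $0<u<\varepsilon$. Then $\|\tilde\phi\|\le C/r$. Averages of
continuous subcaloric functions are subcaloric. So
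$\mathcal Q\tilde\phi(x,t)\le0$ whenever $d>2r$ on the averaging region.

\emph{Step 2: three likely events.} Comparison with circles shows that
$\gamma_{t'}\subset\gamma_t^{(r/100)}$ for $0\le t'-t\le3\varepsilon$. We
claim that the following hold up to time $8$, outside an event of
probability $Cr\log^{14}L$.
\begin{enumerate}[(a)]
\item $\Gamma_{t'}\subset\Gamma_t^{(r/100)}$ whenever
$0\le t'-t\le3\varepsilon$.
\item Every interval of length $\varepsilon$ contains a time at which the
configuration is regular and each contour has more than $r^4L$ edges.
\item The supremum in Lemma \ref{le:mass}, for $\tilde\phi$, is at most
$r^6/10$.
\end{enumerate}
For (b), use Lemma \ref{le:def}, \eqref{small} and Markov's inequality.
For (c), use Markov's inequality and $L^{-1/5}=r^8$. For (a), consider a
monochromatic square with $\ell=\lfloor rL/200\rfloor$ cells per side. To
bound the probability that its center flips, we may assume by monotonicity
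that all spins outside it have the opposite sign. Consecutive letters of
its boundary word are then exchanged at rate $1/2$, so each letter
performs a simple random walk. This description remains valid, and the
center does not flip, until some letter has moved by $\ell/10$ places.
That has probability at most $CLe^{-c/r}$ within the time
$3\varepsilon L^2$. A union bound over positions and jump times, with the
strong Markov property, gives (a).

\emph{Step 3: conclusion.} On these events we show that
$\dist(\Gamma_t,\gamma_t)\ge2.5r$ for $t<T_\gamma$. For $t\le3\varepsilon$
this follows from (a). Let $t>3\varepsilon$ and assume the claim up to
time $t-\varepsilon$. Choose $t'\in[t-2\varepsilon,t-\varepsilon]$ as in
(b). We have $\mu_0(\tilde\phi)=0$, and $\mathcal Q\tilde\phi\le0$ on
$\Gamma_u$ for $u\le t'$. So $\mu_{t'}(\tilde\phi)\le r^6/10$ by (c).

If the claim failed at $t$, some point of $\Gamma_{t'}$ would be within
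$2.52r$ of $\gamma_u$ for all $u\in[t',t'+\varepsilon]$. Then
$\tilde\phi\ge r^2/5$ on at least $r^4L$ vertices of its contour, so that
$\mu_{t'}(\tilde\phi)\ge r^6/5$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{le:short}]
Assume $\eta<1$. For the inclusion, apply Proposition \ref{pr:avoid} to
circles of radius $\eta/4$, centered at those points of a fixed fine grid
in $[-1,1]^2$ that are at distance at least $\eta/2$ from $\Gamma_0$.

For the area, tile $[-1,1]^2$ by squares $Q$ of small fixed side $\delta$.
Take smooth functions $0\le\phi_Q\le1$, equal to one near $Q$ and supported
in the tripled square. By Lemma \ref{le:mass}, w.h.p.\
$\mu_t(\phi_Q)\le\mu_0(\phi_Q)+o(1)$ for all $Q$ and all
$t\le(\log L)^{-1/4}$. So, with at most $C/\delta$ exceptions, the squares
satisfy $\mu_t(\phi_Q)\le\delta/100$ throughout. In such a square, the
relative isoperimetric inequality bounds the area of the minority sign by
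$\mu_t(\phi_Q)^2\le\delta\mu_t(\phi_Q)/100$. In particular the majority
sign never changes. Summing over all squares gives
$|\A(t)\triangle\A(0)|\le C\delta$.
\end{proof}

\section{Proof of Proposition \ref{pr:annuli}}

We return to lattice units, and set $r_0=L^{0.98}$, $r_1=L^{0.99}$ and
$n=\lceil L^{0.05}\rceil$.

\smallskip
\noindent\textbf{Sketch of the strategy.} The distance $w$ between two
neighboring pieces of the interface roughly solves a heat equation.
Therefore $\sum\log(w+r_0)$ grows at a rate comparable to
$\sum|\nabla\log(w+r_0)|^2$. We show that, in spite of reconnections and
of vertical tangents, the time integral of this rate is $O(L\log L)$. At a
typical time the total variation of $\log w$ is then $o(\log L)$. So some
scale between $r_0$ and $r_1$ is never attained by $w$, and at that scale
the interface does not branch.

\subsection{The logarithmic estimate}
A \emph{gap} is a connected component $I$ of
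$(\{x\}\times\R)\setminus\Gamma$, where $x\in\Z$. Sums over gaps will run
over the bounded ones. For such a gap, let $w=w(I)$ be its length. Define
$q=q(I)\in[2,\infty]$ so that $w+q$ is the length of the shortest path in
$\Gamma$ between its ends. A \emph{slab} is a maximal vertical column of
cells of equal sign. Each gap lies on the sides of two slabs. A slab is
\emph{simple} if it is bounded and has exactly one gap on each side.

Let $\sigma$ be regular. A \emph{block} is a sequence of gaps
$I_0,\dots,I_n$ on the lines $x=kn,\dots,kn+n$, for some $k\in\Z$, such
that $I_{i-1}$ and $I_i$ are the gaps of a simple slab $J_i$. Let
$f_i<f'_i$ be the heights of the ends of $I_i$, and $w_i=f'_i-f_i$. The
lower ends lie on an arc of $\Gamma$, the \emph{floor}, and the upper ends
on another, the \emph{ceiling}. The block is \emph{tame} if
\begin{equation}\label{mono}
(f_i)\text{ and }(f'_i)\text{ are monotone},\qquad
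|f_n-f_0|\le n^2,\qquad|f'_n-f'_0|\le n^2,
\end{equation}
and $q(I_0)\ge5(w_0+r_0)$. Put
\begin{gather*}
\psi(w)=\Big(\frac1{w_++r_0}-\frac1{r_1}\Big)_+,\qquad
\Phi(k)=\frac k{|k|+n-1},\\
S(\sigma)=\sum_{\text{tame blocks}}\big(\psi(w_0)-\psi(w_n)\big)
\big(\Phi(f'_n-f'_0)-\Phi(f_n-f_0)\big).
\end{gather*}
Each term of $S$ is nonnegative, since $\psi$ is nonincreasing and $\Phi$
is increasing.

\begin{proposition}\label{pr:gap}
We have $g_*[S]\le CL\log L$.
\end{proposition}

\begin{proof}
\emph{Step 1: a functional that ignores reconnections.} Define $\Psi$ on
$\Z$ by $\Psi(1)=0$ and $\Psi(w+1)-\Psi(w)=\psi(w)$. For any $\sigma$, let
$F(\sigma)=\sum_I\Psi(w(I))$. Then $0\le F\le KL\log L$.

Since $\Psi(1)=0$, the function $F$ depends only on the set of vertices of
$\Gamma$. So flipping a neck does not change $F$. Flipping an unstable
cell changes it by $O(\log L)$, and this happens at most $KL$ times.
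Flipping a corner changes it by at most $2/r_0$, because a vertex that is
added or removed has a vertical neighbor that stays in $\Gamma$. Put
$D(\sigma)=\sum_{z\text{ corner}}(F(\sigma^z)-F(\sigma))$. Dynkin's
formula gives $g[D]\le CL\log L$.

We now discard the irregular $\sigma$. Terms with $\sigma$ irregular and
$\sigma^z$ regular contribute $O(B/r_0)$. By antisymmetry and the
Cauchy--Schwarz inequality, terms with both irregular contribute at most
$Cr_0^{-1}(\cE(g)LB)^{1/2}\le L$ in absolute value. Thus
$g_*[D]\le CL\log L$.

In a regular configuration, each flip lengthens one gap and shortens
another, by one unit. Let $p(I)$ and $m(I)$ count the flips that lengthen
and shorten $I$. Put
\[
v(I)=p(I)-m(I),\qquad
\iota(I)=m(I)\big(\psi(w-1)-\psi(w)\big)\le C(w+r_0)^{-2}.
\]
Then $D\ge\sum_I[p\,\psi(w)-m\,\psi(w-1)]$; the inequality arises because
closing a gap of length one costs nothing. Hence
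\begin{equation}\label{s1}
g_*\Big[\sum_I\big(\psi(w)v(I)-\iota(I)\big)\Big]\le CL\log L .
\end{equation}

\emph{Step 2: vertical tangents.} Call $I$ a \emph{tip} if
$q\le10(w+r_0)$, and let $V=\sum_{\rm tips}(w+r_0)^{-2}$. The path between
the ends of a tip makes steps in both horizontal directions. So a
horizontal edge $e$ at its lower end has $\delta(e)\le w+q+1$. It follows
that $V\le CW_{r_0}$, and $g_*[V]\le CL\log L$ by Lemma \ref{le:hardy}.

We claim that in \eqref{s1} the weight $\psi(w)$ may be replaced by
\[
u(I)=u(w,q)=\min\big\{\psi(w),\ q(w+r_0)^{-2}\big\}.
\]
The difference $\tilde u=\psi-u$ lies in $[0,(w+r_0)^{-1}]$ and vanishes
if $q\ge w+r_0$. In $g_*[\sum\tilde uv]$, the flips that destroy
regularity contribute $O(B/r_0)$. Pair each remaining flip that lengthens
a gap $I$ into a gap $I^z$ with the reverse flip. The pair contributes
\[
\big(g(\sigma)-g(\sigma^z)\big)\tilde u(I)
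+g(\sigma^z)\big(\tilde u(I)-\tilde u(I^z)\big).
\]
The flip moves one end of the gap by one step along its contour, so $q$
changes by at most $2$. Thus the contribution vanishes unless both gaps
are tips, and $|\tilde u(I)-\tilde u(I^z)|\le C(w+r_0)^{-2}$. By the
Cauchy--Schwarz inequality, the sum over all pairs is at most
$C(\cE(g)g_*[V])^{1/2}+Cg_*[V]\le CL\log L$ in absolute value. This proves
the claim.

\emph{Step 3: summation by parts.} A slab $J$ is a rectangle with at most
four \emph{angles}. Call an angle \emph{closed} if the vertical edge of
$\partial J$ issued from it is in $\Gamma$. By regularity, two angles at
the same height are not both closed. To an end $y$ of a gap $I$ on a side
of $J$, give the score $+1$ if $y$ is not an angle of $J$, the score $-1$
if $y$ is an angle and the other angle at that height is closed, and the
score $0$ otherwise. Let $v(I,J)$ be the sum of the scores of the two
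ends.

The gap can be lengthened at $y$ exactly when $\Gamma$ turns at $y$. In
that case $y$ is an angle of just one of the two adjacent slabs; otherwise
it is an angle of both. The gap can be shortened at $y$ by flipping a cell
of $J$ exactly when the score is $-1$. Therefore $v(I)=\sum_Jv(I,J)$, and
\[
\sum_Iu(I)v(I)=\sum_JY(J),\qquad\text{where }Y(J)=\sum_Iu(I)v(I,J).
\]

We claim that the negative parts of the $Y(J)$ add up to at most $CV$.
Suppose that $v(I',J)=-k<0$ for a bounded gap $I'$. Then both ends of $I'$
are angles, so $I'$ is a whole side of $J$, and the opposite side has $k$
closed angles. The gaps $I_i$ on that side, if there are any, satisfy
\[
v(I_i,J)\ge k,\qquad w(I_i)\le w(I'),\qquad q(I')\le2+\sum_iq(I_i).
\]
For the last inequality, go around $J$, bypassing each $I_i$ along its
shortest path. The function $u$ is nonincreasing in $w$, and nondecreasing
and subadditive in $q$. Writing $w'=w(I')$ and $\bar q=\sum_iq(I_i)$, we
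get
\[
Y(J)\ge k\big(u(w',\bar q)-u(w',\bar q+2)\big).
\]
The right side is zero unless $I'$ is a tip, and it is always at least
$-4(w'+r_0)^{-2}$. The claim follows.

\emph{Step 4: reduction to tame blocks.} Call a gap \emph{exceptional} if
it is not one of the gaps $I_1,\dots,I_{n-1}$ of a block satisfying
\eqref{mono}. To count these gaps, let $U\le KL/n^2+U_{n^2}$ be the total
number of U-turns.

A side of a slab with no gap is the base of a U-turn, and so is the
segment between two consecutive gaps on one side. Hence at most $CU$
bounded gaps lie on non-simple slabs, and at most $CnU$ belong to no
block. There are at most $KL/n$ blocks. At most $CU$ of them are not
monotone, and at most $CL/n^2$ violate the bounds in \eqref{mono}. So
there are at most $CL/n+CnU_{n^2}$ exceptional gaps. By \eqref{small},
their contribution to $g_*[\sum\iota]$ is at most
$Cr_0^{-2}(L^3/n+n^5B)\le L$.

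Along a block satisfying \eqref{mono}, $w$ and $q$ vary by $O(n^2)$. If the
block is not tame, all its gaps are therefore tips, and the sum of $\iota$
over tips is at most $CV$. If it is tame, then $u=\psi$ on all its gaps.
Together with Steps 1--3, this gives
\begin{equation}\label{s4}
g_*\Big[\sum_{\text{tame blocks}}Z\Big]\le CL\log L,\qquad
Z=\sum_{i=1}^nY(J_i)-\sum_{i=1}^{n-1}\iota(I_i).
\end{equation}

\emph{Step 5: averaging in a tame block.} Reading off the scores, we find
\[
Y(J_i)=\epsilon_i\big(\psi(w_{i-1})-\psi(w_i)\big),\qquad
\epsilon_i=\sgn(f'_i-f'_{i-1})-\sgn(f_i-f_{i-1}).
\]
For $0<i<n$, the flips that alter $I_i$ are exactly the moves
$f_i\to f_i\pm1$ and $f'_i\to f'_i\pm1$ that preserve monotonicity. Let
$p_i$ and $m_i$ count those that increase and decrease $w_i$, so that
$p_i-m_i=\epsilon_{i+1}-\epsilon_i$. These formulas define $Z$ for
\emph{all} pairs of monotone sequences with the given end values, even
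crossing ones, and $|Z|\le Cn^2/r_0^2$. Summing by parts,
\[
Z=\epsilon_1\psi(w_0)-\epsilon_n\psi(w_n)
+\sum_{i=1}^{n-1}\big(p_i\psi(w_i)-m_i\psi(w_i-1)\big).
\]
Let $\nu$ be the uniform law on these pairs. The last sum adds the
increments of $\sum_i\Psi(w_i)$ over all moves. Each move has a reverse,
so this sum has $\nu$-mean zero. In a uniform composition of $k\ge0$ into
$n$ nonnegative parts, a given part is positive with probability
$\Phi(k)$. Hence $\nu[Z]$ is exactly the term of $S$ associated with the
block.

Group the pairs (configuration, tame block) into classes, by fixing the
ends of $I_0$ and $I_n$ and the part of $\Gamma$ outside the floor and the
ceiling. Define $h$ as for windows. A pair of monotone sequences is a pair
of two-letter words of length at most $2n^2$, and the moves above are the
exchanges of consecutive letters. If such a move preserves regularity, the
block remains a tame block. A flip alters only two gaps, so
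$\sum_{\rm classes}\cE_\circ(h)\le CB$. By \eqref{pinsker}, replacing $Z$
with $\nu[Z]$ in \eqref{s4} costs at most $Cn^4r_0^{-2}(BL^3)^{1/2}\le L$.
\end{proof}

\subsection{Proof of Proposition \ref{pr:annuli}: conclusion}
Let $S'$ be the analog of $S$ for horizontal gaps. Call $\sigma$
\emph{good} if it is flat and
\begin{equation}\label{good}
W_{r_0}+S+S'\le(\log L)^{3/2}/L .
\end{equation}
By Lemmas \ref{le:hardy} and \ref{le:flat} and Proposition \ref{pr:gap},
we have $g[\mathbf 1\{\text{not good}\}]\le CL^2(\log L)^{-1/2}$. Let
$L^2\tau$ be the first time at which the configuration is good. By
Markov's inequality, $\tau\le(\log L)^{-1/4}$ w.h.p. It remains to
construct $\cN$ for a good configuration, which is a deterministic matter.

\smallskip
\emph{Step 1: the local picture.} A contour of length $\ell\ge r_0$
contributes at least $1/(4\ell)$ to $W_{r_0}$. By \eqref{good} and the
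Cauchy--Schwarz inequality, there are at most $C(\log L)^{3/4}$ contours.

Consider the vertices of $\Gamma$ in a disk of radius $10r_1$. Say that
two of them are on the same \emph{strand} if they are at most $s$ steps
apart along a contour. By \eqref{flat} they are then $O(r_1)$ steps apart,
so this is an equivalence relation. There are at most $CL/s$ strands. Each
extends almost straight for $s\gg r_1$ steps in both directions, and
contours do not cross. So the strands in the disk are parallel up to an
angle $o(1)$, and they form an ordered stack.

Each contour has two \emph{sides}. Given a side and a vertex $y$ of the
contour, let $\rho(y)$ be the distance from $y$ to the next strand on that
side, truncated at $r_1$. Let
$\lambda(w)=\log\big(\min\{\max\{w,r_0\},r_1/2\}\big)$.

\smallskip
\emph{Step 2: the variation of $\lambda(\rho)$.} Fix a side. Suppose that
the direction at $y=(y_1,y_2)$ makes an angle $\theta\le70^\circ$ with the
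horizontal axis. Let $\lambda_v(y)=\lambda(w)$, where $w$ is the length of
the gap adjacent to the strand of $y$, on the given side, on the line
$x=n\lfloor y_1/n\rfloor$. If $\rho(y)<r_1$, then \eqref{flat} gives
\begin{equation}\label{cos}
w=(1+o(1))\,\rho(y)/\cos\theta+O(n).
\end{equation}
U-turns are longer than $L^{1/3}$, so by \eqref{flat} none has a vertical
base near $y$. Thus, as $y$ runs along the contour, each nonzero increment
of $\lambda_v$ has the form $\Delta=\pm(\lambda(w_n)-\lambda(w_0))$ for a
block. This block has $r_0/2\le w_0,w_n\le0.6r_1$, and its floor and
ceiling rise or fall by $O(n)$. They lie on different strands, so
$q(I_0)\ge s/2$. Each block is used at most twice.

At most $CL^{2/3}$ of these blocks contain a U-turn, and for them
$|\Delta|\le Cn/r_0$. Their total contribution is $o(1)$. The others are
tame. Since $\Phi'\ge c/n$ on $[-Cn,Cn]$, each of them contributes at
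least $c\Delta^2/n$ to $S$. There are at most $KL/n$ blocks, so the sum
over all sides satisfies
\[
\sum|\Delta|\le o(1)+C(LS)^{1/2}\le C(\log L)^{3/4}.
\]

Define $\lambda_h$ in the same way with the axes exchanged, and let
$\lambda_*$ be the minimum of those among $\lambda_v,\lambda_h$ that are
defined. By \eqref{cos}, we have $\lambda_h\le\lambda_v$ wherever
$\lambda_v$ starts or ceases to be defined, and vice versa. So the total
variation of $\lambda_*$, summed over all sides, is at most
$C(\log L)^{3/4}$. Also $\lambda_*=\lambda(\rho)+O(1)$.

\smallskip
\emph{Step 3: a missing scale.} On each side, the values of
$\lambda(\rho)$ span an interval. The number and the total length of these
intervals are both $O((\log L)^{3/4})$, whereas the range of $\lambda$ has
length of order $\log L$. So this range contains an interval of length
$c(\log L)^{1/4}$ that meets none of them. In other words, there are
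$\Lambda=\exp(c(\log L)^{1/4})$ and $r\in[\Lambda r_0,r_1/\Lambda]$ such
that every side is either \emph{thin}, with $\rho\le r/\Lambda$
everywhere, or \emph{thick}, with $\rho\ge\Lambda r$ everywhere.

\smallskip
\emph{Step 4: the annuli.} Along a thin side, the side that faces it is
locally constant, hence constant, and it is thin as well. No side faces
itself. Indeed, the two facing strands would then be run in opposite
directions. As $y$ advances along the contour, the nearest point of the
facing strand would move backward at the same average speed, with jumps
$O(r)$. The two points would eventually be fewer than $s$ steps apart,
although they lie on different strands.

The thin sides are thus matched in pairs. Join two sides if they are
matched or belong to the same contour. Crossing a stack through thin
sides, one reaches a thick side after at most $CL/s$ strands, and so
within a distance $O(Lr/(s\Lambda))=o(r)$. The components of our graph are
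therefore paths with two thick ends. Each is a \emph{bundle} of distinct
contours that run within distance $o(r)$ of each other.

Choose one contour in each bundle. All of $\Gamma$ lies within $o(r)$ of
the chosen contours. Moreover, two vertices of chosen contours at distance
at most $\Lambda r/2$ lie on the same strand. Convolve the parametrization
of each chosen contour with a smooth symmetric kernel of width $r$. By
\eqref{flat}, the resulting curve $\tilde X$ satisfies
\[
|\tilde X-X|=o(r),\qquad|\tilde X'|_1=1+o(1),\qquad|\tilde X''|=o(1/r).
\]
These curves are therefore embedded, and have disjoint tubular
neighborhoods of radius $2r$. Take their tubular neighborhoods of radius
$r$, perturb the boundaries slightly to make them analytic, and scale by
$1/L$. This is $\cN$. Its perimeter is at most $(2+o(1))K$, and its area
and width are $O(r/L)=o(L^{-1/100})$. The distance from its boundary to
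$\Gamma_\tau$ is at least $r_0/(2L)\ge4L^{-1/40}$. \qed

\end{document}
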